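\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\oH}{\overline H}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title[$K$-exclusion and last-passage shapes]{Invariant measures of $K$-exclusion and differentiability of planar last-passage shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the totally asymmetric $K$-exclusion process has a spatially ergodic invariant measure at every density, and that its effective Hamiltonian is strictly concave. This follows from a second result: the shape function of planar directed last-passage percolation is $C^1$ for nonnegative i.i.d.\ weights with a moment of order greater than two and no atom at the top of their support. The proof resembles the scheme of small oscillation, large oscillation and gluing that Gao used for Hamilton-Jacobi equations in 1d.
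\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Fix an integer $K\geq1$. The totally asymmetric $K$-exclusion process $\eta_t$ is the Markov process on $\{0,\dots,K\}^{\ZZ}$ with generator
\[
\mathcal L\varphi(\eta)=\sum_{x\in\ZZ}\mathbf 1_{\{\eta(x)\geq1,\ \eta(x+1)\leq K-1\}}\big[\varphi(\eta^{x,x+1})-\varphi(\eta)\big].
\]
Here $\eta^{x,x+1}$ is $\eta$ with one particle moved from $x$ to $x+1$. The height $h(x,t)$ increases by one at each such jump, and $\eta_t(x)=h(x-1,t)-h(x,t)$. Sepp\"al\"ainen \cite{Sep} proved that the height homogenizes: if the initial data converge, then $-h(\lfloor rx\rfloor,rt)/r$ converges as $r\to\infty$ to the solution of
\begin{equation}\label{HJ}
\overline u_t+\oH(\overline u_x)=0,
\end{equation}
where $\oH$ is a concave function on $[0,K]$.

The role of correctors is played by the invariant measures that are ergodic under spatial shifts. For $K=1$ these are the Bernoulli measures \cite{Lig}. For $K\geq2$ there is no formula, and it has been an open problem since \cite{Sep} whether there is one for each density. Rezakhanlou \cite{Rez} and Bahadoran-Guiol-Ravishankar-Saada \cite{BGRS} showed that the densities of the extremal shift-invariant equilibria form a closed set, and that $\oH$ is affine across each gap of that set. The obstacle is therefore a possible \emph{flat piece}, by which we mean an interval where $\oH$ is affine.

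Flat pieces do occur in time-independent media in 1d. They appear in the homogenization theorems of Armstrong-Tran-Yu \cite{ATY} and Gao \cite{Gao}, where they are handled by gluing two extremal stationary solutions. In the viscous case, Kosygina-Yilmaz \cite{KY} showed that the effective Hamiltonian is constant across each interval of slopes without correctors.

By duality, a flat piece in \eqref{HJ} is a corner of the shape function of a last-passage percolation model. The absence of corners is a long-standing conjecture in its own right, already for the corner growth model with i.i.d.\ weights. That shape is explicit for exponential and geometric weights \cite{Rost,Joh}. For general weights, Martin \cite{Mar2} found its asymptotics at the boundary. Differentiability at the edge of a percolation cone was proved by Auffinger-Damron \cite{AD} for first-passage percolation; see \cite{GRS1} for the last-passage version. Bakhtin-Dow \cite{BD1,BD2} proved differentiability for models in continuous space, using shears of the environment that are not available on a lattice. Differentiability is a hypothesis in the work of Georgiou, Rassoul-Agha and Sepp\"al\"ainen \cite{GRS1,GRS2} on Busemann functions and geodesics. It is also tied to the problem of Mairesse-Prabhakar \cite{MP} on fixed points of queues.

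These are the closest results that we know. We rule out corners for general weights, and deduce the existence of all the invariant measures.

\subsection{Assumptions and main results}

\begin{theorem}\label{thmK}
Let $K\geq1$. For each $\rho\in[0,K]$, the totally asymmetric $K$-exclusion process has exactly one shift-ergodic invariant measure $\nu_\rho$ with mean $\rho$. Moreover:

$(1)$ From any shift-ergodic initial law with mean $\rho$, the law of $\eta_t$ converges weakly to $\nu_\rho$.

$(2)$ Each $\nu_\rho$ is mixing under shifts, and every invariant, shift-invariant probability measure is a mixture of the $\nu_\rho$.

$(3)$ $\oH(\rho)=\nu_\rho[\eta(0)\geq1,\ \eta(1)\leq K-1]$, and $\oH$ is strictly concave on $[0,K]$.
\end{theorem}

The second theorem concerns the following model.

\medskip
\textbf{(A1)} Steps: $\cS\subset\ZZ^2$ is finite, and some linear form is positive on $\cS$. The convex cone $\cC$ generated by $\cS$ has nonempty interior $\cC^\circ$, and each point of $\cC\cap\ZZ^2$ is a sum of elements of $\cS$.

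\medskip
\textbf{(A2)} Weights: $(\omega_v)_{v\in\ZZ^2}$ are i.i.d.\ and nonnegative, and $\EE[\omega_0^{p_0}]<\infty$ for some $p_0>2$.

\medskip
A \emph{path} is a sequence $\pi=(v_0,\dots,v_m)$ in $\ZZ^2$ with increments in $\cS$. Denote
\[
\omega(\pi):=\sum_{i=1}^m\omega_{v_i},\qquad \Delta\pi:=v_m-v_0,\qquad G(v,v'):=\max_{\pi\text{ from }v\text{ to }v'}\omega(\pi).
\]
The weight of the initial vertex is not counted. The \emph{shape function} is $g(\xi):=\lim_{r\to\infty}G(0,\lfloor r\xi\rfloor)/r$ for $\xi\in\cC^\circ$. Let $b\in[0,\infty]$ be the essential supremum of $\omega_0$.

\medskip
\textbf{(A3)} Nondegeneracy at $\xi\in\cC^\circ$: either $\PP[\omega_0=b]=0$, or $\cS=\{e_1,e_2\}$ and $g(\xi)<b|\xi|_1$.

\begin{theorem}\label{thmG}
Under \textbf{(A1)-(A3)}, $g$ is differentiable at $\xi$. In particular, under \textbf{(A1)-(A2)}, $g\in C^1(\cC^\circ)$ whenever the law of $\omega_0$ is continuous or unbounded.
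\end{theorem}

\begin{remark}
The corner growth model is the case $\cS=\{e_1,e_2\}$. There one may add a constant to the weights, so it is enough that they are bounded below. Thus the differentiability hypotheses of \cite{GRS1,GRS2} hold for all continuous weights that are bounded below and have a moment of order greater than two. We do not prove strict concavity of $g$ or differentiability of $\oH$, and we do not treat partially asymmetric jumps.
\end{remark}

\subsection{Main difficulty and main idea}

Let us recall the scheme of \cite{Gao}, which builds on \cite{ATY}. The oscillation of the medium is compared with the barrier between branches of the Hamiltonian. If it is small, the gradient is confined to one side of the barrier. If it is large, the line is cut at the points where a level is crossed, and solutions are glued together from the pieces. A flat piece is described by its two extremal slopes.

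Our proof resembles this scheme, but the estimates of \cite{Gao} do not apply. Our medium depends on time, and there are no branches to define a barrier. We take the barrier from the flat piece itself. If $g$ has a corner, its two extremal supergradients show that a sideways move of size $\ell$ costs a path about $\ell$. We compare the oscillation with this cost at every scale. Let $n(\ell)$ be the longest time over which a strip of width of order $\ell$ has small oscillation.

(1) Small oscillation confines optimal paths. As a result, a path can wait in the strip for a time of order $n(\ell)$ at a cost of order $\ell$. The confinement also gives $n(\ell)\leq C\ell^3$.

(2) Suppose that a strip wider by a large fixed factor had large oscillation within a time of order $n(\ell)$. The gain would exceed the cost of waiting. Relative to an extremal supergradient, slow sideways motion in one direction is almost free. So we could glue gains from independent strips into a path whose weight exceeds what $g$ allows.

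Apart from the effect of very large weights, (2) makes $n(\ell)$ grow faster than any power, which contradicts (1).

Several tools come from elsewhere. The counting in Lemma \ref{decomp} is a coarse-graining argument in the style of Kesten \cite{Kes}. Lemma \ref{upper} is a form of the fluctuation bound of Wehr-Aizenman \cite{WA} and Newman-Piza \cite{NP}, proved by resampling as in Bates-Chatterjee \cite{BC}. Section \ref{secK} uses the envelope property of \cite{Sep}, the coupling of \cite{Lig}, and a convexity argument of the kind found in \cite{MP}.

\section{Preliminaries}

\subsection{Lattice animals}

We use the following theorem of Martin \cite{Mar1}.

\begin{lemma}\label{animal}
Let $(Y_v)_{v\in\ZZ^2}$ be i.i.d.\ and nonnegative, with $I:=\int_0^\infty\PP[Y_0>t]^{1/2}dt<\infty$. Let $A_m$ be the largest sum of the $Y_v$ over a connected set of $m$ sites containing the origin. Then $\limsup_{m}A_m/m\leq CI$ almost surely, where $C$ is universal.
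\end{lemma}

By Markov's inequality, $I\leq C_p\|Y_0\|_{L^p}$ for every $p>2$.

\subsection{The shape function}

The next lemma is standard.

\begin{lemma}\label{shape}
Assume \textbf{(A1)-(A2)}. There is a finite, concave, positively $1$-homogeneous function $g$ on $\cC^\circ$ such that, almost surely, $G(0,z_r)/r\to g(\zeta)$ for every $\zeta\in\cC^\circ$ and every sequence $z_r\in\ZZ^2$ with $z_r/r\to\zeta$.
\end{lemma}

\begin{proof}
For $z\in\cC^\circ\cap\ZZ^2$, Kingman's theorem gives a deterministic limit $g(z)$ of $G(0,rz)/r$. A path from $0$ to $rz$ lies in a connected set of $O(r)$ sites, so the limit is finite by Lemma \ref{animal}. On rational points $g$ is homogeneous, nonnegative and superadditive. Hence it extends to a continuous concave function on $\cC^\circ$. By \textbf{(A1)} and $\omega\geq0$,
\begin{equation}\label{mono}
G(v,v')\leq G(y,y')\qquad\text{if } v-y,\ v'-v,\ y'-v'\in\cC.
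\end{equation}
So $G(0,z_r)$ lies between the passage times to multiples of two rational vectors, which can be taken arbitrarily close to $\zeta$.
\end{proof}

\section{Reduction to last-passage percolation}\label{secK}

In this section we deduce Theorem \ref{thmK} from Theorem \ref{thmG}. Take
\[
\cS=\{(1,0),(0,1),(-1,K)\},\qquad \cC=\{(x,y):y\geq Kx^-\},
\]
where $x^-=\max\{-x,0\}$, and let the weights be exponential with mean one. Then \textbf{(A1)-(A3)} hold at every $\xi\in\cC^\circ$.

\subsection{The effective Hamiltonian}

We say that $\eta$ has \emph{density} $R(\eta)=\rho$ if its averages over $[1,m]$ and over $[-m,-1]$ both tend to $\rho$. Under a shift-invariant law the density exists almost surely. Define
\begin{equation}\label{Hbar}
\oH(\rho):=\inf_{(x,y)\in\cC^\circ}\frac{y+\rho x}{g(x,y)},\qquad 0\leq\rho\leq K.
\end{equation}
The following lemma identifies this with the function in \eqref{HJ}. It is due to Sepp\"al\"ainen \cite{Sep}, and we include the proof in our coordinates.

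\begin{lemma}\label{current}
If $\eta_0$ is a fixed configuration with density $\rho$ and $h(0,0)=0$, then $h(0,t)/t\to\oH(\rho)$ in $L^1$.
\end{lemma}

\begin{proof}
Attach independent rate one Poisson clocks to the sites. When the clock at $x$ rings, $h(x)$ is replaced by
\[
\min\{h(x)+1,\ h(x-1),\ h(x+1)+K\}.
\]
This update commutes with infima and with adding constants. Let $w^a(x,t)$ be the height started from $K(x-a)^-$ and driven by the same clocks. The identity
\begin{equation}\label{envelope}
h(x,t)=\inf_{a\in\ZZ}\{h(a,0)+w^a(x,t)\}
\end{equation}
holds at $t=0$, and therefore for all $t$.

Let $T(x,j)$ be the first time at which $w^0(x,\cdot)\geq j$. For $j>Kx^-$, it exceeds
\[
\max\{T(x,j-1),\ T(x-1,j),\ T(x+1,j-K)\}
\]
by a mean one exponential variable, and these variables are independent. So $T(x,j)$ has the law of $\omega_0+G(0,(x,j-1))$. By superadditivity, $g$ is strictly increasing in $y$. Lemma \ref{shape} now gives, in probability,
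\[
w^0(\lfloor xt\rfloor,t)/t\to\Gamma(x):=\inf\{y>Kx^-:g(x,y)>1\}.
\]

The function $a\mapsto h(a,0)+w^a(0,t)$ is $K$-Lipschitz. It is bounded below by $h(a,0)+K\max\{a,0\}$, which is nondecreasing in $|a|$ on each half-line. Fix $M>1$. Since the first particle and the first hole of $w^a$ jump at rate one, the lower bound is attained at $a=\pm\lceil Mt\rceil$ with probability tending to one. So at $x=0$ we may restrict \eqref{envelope} to $|a|\leq\lceil Mt\rceil$ and approximate it on a finite grid. Since $w^a(0,t)$ has the law of $w^0(-a,t)$, we obtain, in probability,
\[
h(0,t)/t\to\inf_{|x|\leq M}\{\Gamma(x)+\rho x\}.
\]
The limit cannot depend on $M$, so it equals $\inf\{y+\rho x:g(x,y)>1\}=\oH(\rho)$. Finally, $h(0,t)$ lies between zero and the number of rings at $0$, which gives convergence in $L^1$.
\end{proof}

\begin{lemma}\label{strict}
$\oH$ is strictly concave on $[0,K]$.
\end{lemma}

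\begin{proof}
STEP 1: The boundary of $\cC$. Let $e$ be $(1,0)$ or $(-1,K)$, and let $s>0$. A path from $0$ to $re+\lfloor sr\rfloor e_2$ has at most $(1+2s)r$ steps, and at most $sr$ of them differ from $e$. The exponential growth rate of the number of such paths tends to zero with $s$. Cram\'er's bound and a union bound give $\limsup_{s\to0}g(e+se_2)\leq1$. On the other hand, Rost's formula \cite{Rost} for the exponential model with the two steps $e,e_2$ gives
\[
g(e+se_2)\geq(1+\sqrt s)^2.
\]
So $g$ extends continuously to $\cC$, with $g(e)=1$, and it is positive away from the origin. Because of the square root, no linear form that dominates $g$ agrees with it at $e$.

STEP 2. By \eqref{Hbar}, $\oH$ is concave, and it is positive on $(0,K)$. Suppose it is affine on $[\rho_1,\rho_2]\subset(0,K)$, where $\rho_1<\rho_2$. Let $\xi\in\cC\setminus\{0\}$ attain the infimum in \eqref{Hbar} at the midpoint. The affine function $\rho\mapsto(\xi_2+\rho\xi_1)/g(\xi)$ dominates $\oH$ and equals it at the midpoint, so it equals $\oH$ on $[\rho_1,\rho_2]$. Hence the two distinct linear forms
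\[
(x,y)\mapsto(y+\rho_ix)/\oH(\rho_i),\qquad i=1,2,
\]
dominate $g$ and agree with it at $\xi$. By STEP 1, $\xi\in\cC^\circ$. This contradicts Theorem \ref{thmG}.
\end{proof}

\subsection{Invariant measures}

A \emph{Ces\`aro limit} of a process is a subsequential weak limit of the time averages of its law. Our processes are Feller on a compact space, so Ces\`aro limits exist and are invariant.

\begin{lemma}\label{cesaro}
If $\eta_0$ has a shift-invariant law and $R(\eta_0)=\rho$ almost surely, then $R=\rho$ almost surely under every Ces\`aro limit $\nu$. Moreover, $\nu[\eta(0)\geq1,\ \eta(1)\leq K-1]=\oH(\rho)$.
\end{lemma}

\begin{proof}
The mean is conserved, so $\int R\,d\nu=\rho$. Let $F=\{\eta(0)\geq1,\ \eta(1)\leq K-1\}$. Then $\EE[h(0,t)]=\int_0^t\PP[\eta_s\in F]ds$, and Lemma \ref{current} gives $\nu[F]=\oH(\rho)$. The same lemma, applied to the process started from $\nu$, gives $\nu[F]=\int\oH(R)d\nu$. So equality holds in Jensen's inequality, and $R$ is constant by Lemma \ref{strict}.
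\end{proof}

\begin{lemma}\label{couple}
Let $(\eta_0,\zeta_0)$ have a shift-invariant law with $R(\eta_0)=R(\zeta_0)=\rho$ almost surely. If both processes use the same clocks, then $\EE|\eta_t(0)-\zeta_t(0)|\to0$.
\end{lemma}

\begin{proof}
A ring at $x$ changes $\sum_{y=x,x+1}|\eta(y)-\zeta(y)|$ by $0$ or $-2$. Indeed, if only $\eta$ jumps, then $\zeta(x)=0<\eta(x)$ or $\zeta(x+1)=K>\eta(x+1)$, so one of the two terms drops. Call a change by $-2$ a cancellation. By shift invariance, $\EE|\eta_t(0)-\zeta_t(0)|$ decreases at twice the mean rate of cancellations at a given clock. Hence it has a limit, which equals $\EE|\eta(0)-\zeta(0)|$ under any Ces\`aro limit of the pair.

Start the pair from such a Ces\`aro limit. By stationarity, there are almost surely no cancellations. Suppose that $\eta-\zeta$ takes both signs on some interval $[x,y]$ with positive probability. With positive probability, during one unit of time the clocks at $x-1$ and $y$ are silent, and those at $x,\dots,y-1$ ring in an order that packs both configurations to the right end of $[x,y]$. Packed configurations are ordered, so a cancellation has occurred. This is a contradiction.

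Thus $\eta\leq\zeta$ or $\eta\geq\zeta$ almost surely. The ergodic theorem and Lemma \ref{cesaro} give $\EE|\eta(0)-\zeta(0)|=\EE|R(\eta)-R(\zeta)|=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmK}]
Let $\nu_\rho$ be a Ces\`aro limit of the process started from an i.i.d.\ law with mean $\rho$. By Lemma \ref{cesaro}, $R=\rho$ almost surely under $\nu_\rho$. Apply Lemma \ref{couple} with $\zeta_0$ of law $\nu_\rho$ and independent of $\eta_0$. It shows that every shift-invariant initial law with almost sure density $\rho$ converges to $\nu_\rho$. This proves (1), and $\nu_\rho$ is the only such law that is invariant.

If $\eta_0$ is i.i.d., then $\eta_t$ is a factor of an i.i.d.\ sequence, so it is mixing under shifts. Consider the covariance of one local function with the shift of another. Its values for $\eta_t$ and $\zeta_t$ differ by at most $C\,\PP[\eta_t(0)\ne\zeta_t(0)]$, uniformly in the shift. Letting $t\to\infty$ shows that $\nu_\rho$ is mixing, and hence ergodic.

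The density is preserved by shifts and by the dynamics. So the conditional laws, given $R$, of an invariant and shift-invariant measure are again invariant and shift-invariant. They therefore equal $\nu_R$, which proves (2). Lemmas \ref{strict} and \ref{cesaro} give (3).
\end{proof}

\section{Auxiliary lemmas for small oscillation}

For the rest of the paper, assume \textbf{(A1)-(A3)} and suppose that $g$ is \emph{not} differentiable at $\xi$. Constants $c,C>0$ may depend on $\cS$, $\xi$ and the law of the weights. They never depend on the scales $n,\ell$.

\subsection{Extremal slopes and oscillation}

The supergradients of $g$ at $\xi$ are the linear forms that dominate $g$ and agree with it at $\xi$. They form a segment, with endpoints $\lambda_-\ne\lambda_+$.

\begin{notation}
Write $\lambda_\pm=\lambda\pm X$. Then $\lambda(\xi)=g(\xi)$, $X(\xi)=0$ and $X\neq0$. Fix a linear form $\tau$ that is positive on $\cS$, with $\tau(\xi)=1$. We use $(\tau,X)$ as coordinates on $\RR^2$. We call $\tau(v)$ the \emph{time} of $v$, and $\tau(\Delta\pi)$ the \emph{duration} of $\pi$. Denote
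\[
W_\pm(\pi):=\omega(\pi)-\lambda_\pm(\Delta\pi),\qquad W_0(\pi):=\omega(\pi)-\lambda(\Delta\pi).
\]
These are additive under concatenation. The \emph{excess} of $\pi$ is
\begin{equation}\label{excess}
W^*(\pi):=\max\{W_+(\pi),W_-(\pi)\}=W_0(\pi)+|X(\Delta\pi)|.
\end{equation}
\end{notation}

A path that ends at a time $\leq s$ uses only weights at times $\leq s$. A path that starts at a time $\geq s$ uses only weights at times $>s$. We will use the resulting independence several times.

Fix $C_0\geq1$ such that the following hold.

(a) $\tau,|X|,|\lambda_\pm|\leq C_0$ on $\cS$, and $|X|,|\lambda_\pm|\leq C_0\tau$ on $\cC$.

(b) Each point of $\RR^2$ is within $C_0$ of some lattice point in both coordinates.

(c) If $\tau(z)\geq C_0|X(z)|$, then $z\in\cC$.

\noindent Property (c) can be arranged because $\xi\in\cC^\circ$. We always take $n,\ell\geq4C_0$. Fix $p$ with $2<p<\min\{p_0,3\}$, and denote
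\begin{gather*}
Q(n,\ell):=\{|\tau|\leq2n,\ |X|\leq2\ell\},\qquad \osc(n,\ell):=\max_{\pi\subset Q(n,\ell)}W^*(\pi),\\
\Phi(\ell):=\EE\big[\omega_0^p\mathbf 1_{\{\omega_0>\ell\}}\big].
\end{gather*}

\begin{definition}[Oscillation]
Let $\varepsilon>0$ be the constant of Lemma \ref{decomp} below. The medium has \emph{small oscillation} at $(n,\ell)$ if
\begin{align}
\PP[\osc(n,\ell)>\ell/2]&\leq\varepsilon,\label{S1}\\
n\ell^{1-p}\Phi(\ell)&\leq\varepsilon.\label{S2}
\end{align}
Otherwise it has \emph{large oscillation} at $(n,\ell)$.
\end{definition}

\subsection{Decomposition lemma}

\begin{definition}
The \emph{admissible decomposition} of a path $\pi$ at $(n,\ell)$ is obtained as follows. Remove the shortest initial segment $\gamma$ for which
\[
W^*(\gamma)>\ell/2\quad\text{or}\quad|X(\Delta\gamma)|\geq\ell\quad\text{or}\quad\tau(\Delta\gamma)\geq n,
\]
and repeat for as long as possible. The removed segments are the \emph{pieces}, and $m(\pi)$ is their number. What is left is the \emph{remainder}.

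A \emph{marking} is a translation-invariant rule that marks some paths, using only their steps and their own weights, and that marks every path with $W^*>\ell/2$.
\end{definition}

Along a piece or the remainder, the time increases by at most $n+C_0$, and $X$ stays within $\ell+C_0$ of its initial value. In particular,
\begin{equation}\label{many}
m(\pi)\geq\frac{\tau(\Delta\pi)}{2n}-1.
\end{equation}

\begin{lemma}\label{decomp}
There is $\varepsilon\in(0,1/2)$, depending only on $\tau,X,p$, with the following property. Consider any weights satisfying \textbf{(A2)}, keeping the linear forms fixed above, and any marking. Assume
\[
\PP[Q(n,\ell)\text{ contains a marked path}]\leq2\varepsilon,\qquad n\ell^{1-p}\Phi(\ell)\leq2\varepsilon.
\]
Then, almost surely, every path $\pi$ from $0$ of sufficiently long duration satisfies
\begin{equation}\label{main}
W_0(\pi)\leq-\frac\ell4m(\pi)+\ell\,a(\pi)+\frac\ell2,
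\end{equation}
where $a(\pi)$ is the number of unmarked pieces with duration $\geq n$ and $W_0>-\ell/2$.
\end{lemma}

\begin{proof}
Divide the plane into the cells $\{in\leq\tau<(i+1)n,\ j\ell\leq X<(j+1)\ell\}$, $(i,j)\in\ZZ^2$. To each cell attach the box $y+Q(n,\ell)$, where $y$ is a lattice point within $C_0$ of its center. A piece lies in the box of the cell where it starts. Given that cell, there are at most $15$ choices for the cell where the next piece starts.

STEP 1: Few pieces are marked. Fix boxes $Q_1,\dots,Q_k$, not necessarily distinct. Put $\sigma_0=-\infty$. Let $\sigma_i$ be the earliest ending time of a marked path in $Q_i$ that starts at a time $\geq\sigma_{i-1}$, with $\sigma_i=\infty$ if there is none. Each $\sigma_i$ takes finitely many values. For finite $s$, the event $\{\sigma_{i-1}=s\}$ depends on weights at times $\leq s$, so it is independent of the paths that start at times $\geq s$. By induction,
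\[
\PP[\sigma_k<\infty]\leq(2\varepsilon)^k.
\]
If $Q_1,\dots,Q_k$ contain successive marked pieces of one path, then $\sigma_k<\infty$. So the probability that some path from $0$ has $m$ pieces, more than $m/20$ of them marked, is at most $15^m2^m(2\varepsilon)^{m/20}$. For small $\varepsilon$ this is summable in $m$. By the Borel-Cantelli lemma, there is almost surely no such path once $m$ is large.

STEP 2: Large weights contribute little. For each cell, let $Y$ be the sum of $\ell^{-1}\omega_v\mathbf 1_{\{\omega_v>\ell\}}$ over its sites. There are at most $Cn\ell$ terms. After adding independent extra terms, we may assume that these sums are i.i.d. Each term is zero or larger than one, so its mean is at most its $p$-th moment $\ell^{-p}\Phi(\ell)$. Rosenthal's inequality \cite{Ros} for independent nonnegative variables states that
\[
\EE\Big(\sum_i Z_i\Big)^p\leq C_p\Big(\sum_i\EE Z_i^p+\Big(\sum_i\EE Z_i\Big)^p\Big).
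\]
It gives $\EE[Y^p]\leq C\varepsilon$.

A path from $0$ with $m$ pieces is covered by the $5\times5$ blocks of cells centered at the starting cells of its pieces and its remainder. Their union is connected, contains the cell of $0$, and has at most $25(m+1)$ cells. By Lemma \ref{animal}, if $\varepsilon$ is small, then almost surely for all large $m$ and all such paths,
\[
\sum_{v\in\pi}\omega_v\mathbf 1_{\{\omega_v>\ell\}}\leq\frac{m\ell}{20}.
\]

STEP 3: Summation. A piece without its last step has $W_0\leq W^*\leq\ell/2$. So a marked piece ending at $v$ has
\[
W_0\leq\ell/2+C_0+\omega_v\leq2\ell+\omega_v\mathbf 1_{\{\omega_v>\ell\}}.
\]
The unmarked pieces and the remainder have $W_0\leq W^*\leq\ell/2$. An unmarked piece $\gamma$ of duration less than $n$ has $|X(\Delta\gamma)|\geq\ell$, so $W_0(\gamma)\leq-\ell/2$ by \eqref{excess}. Thus all but $a(\pi)$ of the unmarked pieces have $W_0\leq-\ell/2$. With $m=m(\pi)$ large,
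\[
W_0(\pi)\leq2\ell\cdot\frac m{20}+\frac{m\ell}{20}-\frac\ell2\cdot\frac{19m}{20}+\ell\,a(\pi)+\frac\ell2.
\]
Together with \eqref{many}, this proves the lemma.
\end{proof}

\subsection{The time scale of small oscillation}

\begin{lemma}\label{lower}
For each $A\geq1$, the medium has small oscillation at $(A\ell,\ell)$ for all large $\ell$.
\end{lemma}

\begin{proof}
Condition \eqref{S2} holds for large $\ell$ because $p>2$. For \eqref{S1}, fix a small $\alpha>0$ and put $r=\lfloor\alpha\ell\rfloor$. Let $\pi\subset Q(A\ell,\ell)$ go from $v$ to $v'$. Choose $y,y'\in r\ZZ^2$ such that $v-y$ and $y'-v'$ belong to $\cC^\circ$ and have length at most $Cr$. The pairs $(y/r,y'/r)$ lie in a finite set that does not depend on $\ell$. By Lemma \ref{shape}, with probability tending to one, $G(y,y')\leq g(y'-y)+r$ for all of them. On this event, \eqref{mono} gives
\[
\omega(\pi)\leq G(y,y')\leq\lambda_\pm(y'-y)+r\leq\lambda_\pm(\Delta\pi)+C\alpha\ell.
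\]
It remains to choose $\alpha$ with $C\alpha\leq1/2$.
\end{proof}

\begin{lemma}\label{upper}
If the medium has small oscillation at $(n,\ell)$, then $n\leq C\ell^3$.
\end{lemma}

\begin{proof}
Fix lattice points $z_r$ with $z_r/r\to\xi$. Let $\pi_r$ be a maximizing path from $0$ to $z_r$, chosen as a function of $\omega$.

STEP 1. We claim that there are $b'<b$ and $c>0$ such that, almost surely for large $r$, at least $cr$ of the weights on $\pi_r$ are $\leq b'$.

Suppose $\PP[\omega_0=b]=0$. Then $\PP[\omega_0>b']$ is as small as we wish for a suitable $b'<b$. The probability that some path of $k$ steps from $0$ has more than $k/2$ weights above $b'$ is at most $(2|\cS|)^k\PP[\omega_0>b']^{k/2}$, which is then summable. Since $\pi_r$ has at least $\tau(z_r)/C_0$ steps, the claim follows.

Otherwise $b<\infty$, $\cS=\{e_1,e_2\}$, and $g(\xi)<(b-2\alpha)|\xi|_1$ for some $\alpha>0$. The path $\pi_r$ has $k=|z_r|_1$ steps, and for large $r$ the sum of $b-\omega_v$ along it is at least $2\alpha k$. So at least $\alpha k/b$ of its weights are $\leq b-\alpha$. This proves the claim.

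STEP 2: A perturbed medium. For $0<\delta\leq1$, take an independent copy $\omega'$ of $\omega$ and independent Bernoulli variables $B_v$ with mean $\delta$. Define
\[
\omega^\delta_v:=\omega_v+B_v(\omega'_v-\omega_v)^+.
\]
These weights satisfy \textbf{(A2)}. Let $g^\delta$ be their shape function. At each site found in STEP 1, the weight increases by at least $B_v(\omega'_v-b')^+$, and no weight decreases. Conditioning on $\omega$ and using the weak law of large numbers, we get
\begin{equation}\label{gain}
g^\delta(\xi)\geq g(\xi)+c\delta,
\end{equation}
with $c>0$ independent of $\delta$.

STEP 3. The law of $\max\{\omega_0,\omega_0'\}$ has a density $\varphi\in[0,2]$ with respect to the law of $\omega_0$. So $\omega^\delta_0$ has density $1+\delta(\varphi-1)\leq2$, and this density has second moment at most $1+\delta^2$. The box $Q(n,\ell)$ has at most $Cn\ell$ sites. By the Cauchy-Schwarz inequality, the laws of $\omega$ and $\omega^\delta$ in this box are at total variation distance at most
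\[
\big((1+\delta^2)^{Cn\ell}-1\big)^{1/2}.
\]
This is at most $\varepsilon$ for $\delta=c'(n\ell)^{-1/2}$, where $c'>0$ is a small constant.

Mark exactly the paths with $W^*>\ell/2$. By \eqref{S1} and \eqref{S2}, Lemma \ref{decomp} applies to $\omega^\delta$. Since $a(\pi)\leq\tau(\Delta\pi)/n$, it gives
\[
g^\delta(\xi)\leq\lambda(\xi)+\ell/n=g(\xi)+\ell/n.
\]
With \eqref{gain}, we obtain $cc'(n\ell)^{-1/2}\leq\ell/n$, that is, $n\leq C\ell^3$.
\end{proof}

\begin{notation}
For large $\ell$, let $n(\ell)$ be the largest integer $n$ such that the medium has small oscillation at $(n,\ell)$. By Lemmas \ref{lower} and \ref{upper}, it is well defined and
\begin{equation}\label{scale}
n(\ell)/\ell\to\infty,\qquad n(\ell)\leq C\ell^3.
\end{equation}
\end{notation}

\subsection{Existence of links}

Put $C_1:=16C_0^2$. An \emph{$\ell$-link} is a path with $\min\{W_+,W_-\}\geq-C_1\ell$ along which $X$ stays within $C_1\ell$ of its initial value.

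\begin{lemma}\label{link}
Let $\ell$ be large and $n=n(\ell)$. If $z\in\ZZ^2$ satisfies
\begin{equation}\label{range}
n/8\leq\tau(z)\leq n/2,\qquad|X(z)|\leq2\ell,
\end{equation}
then with probability at least $\varepsilon/8$ there is an $\ell$-link from $0$ to $z$.
\end{lemma}

\begin{proof}
STEP 1. Mark the paths with $W^*>\ell/2$, and also those with duration $\geq n$ and $W_0>-\ell/2$. For this marking, $a(\pi)=0$ for every $\pi$. If Lemma \ref{decomp} applied, then \eqref{many} and \eqref{main} would give $g(\xi)\leq\lambda(\xi)-\ell/(8n)$, which is false. So $Q(n,\ell)$ contains a marked path with probability greater than $2\varepsilon$.

By \eqref{S1}, with probability at least $\varepsilon$ we have $\osc(n,\ell)\leq\ell/2$, and $Q(n,\ell)$ contains a path $\gamma$ with duration $\geq n$ and $W_0(\gamma)>-\ell/2$. Removing an initial or a final segment lowers $W_0$ by at most $\ell/2$. So every subpath of $\gamma$ has $W_0\geq-3\ell/2$.

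STEP 2. The time interval of $\gamma$ contains one of the eight intervals $[in/2,(i+1)n/2]$, $-4\leq i\leq3$. Choose the most likely $i$, and translate by a lattice vector using (b). With probability at least $\varepsilon/8$, there is a path $\gamma\subset\{|X|\leq3\ell\}$ that starts at a time $\leq C_0$, ends at a time $\geq n/2-C_0$, and has $W_0\geq-3\ell/2$ on every subpath.

Let $v$ be its first vertex with $\tau(v)\geq5C_0\ell$, and $v'$ its last vertex with $\tau(v')\leq\tau(z)-5C_0\ell$. By \eqref{scale}, $v$ precedes $v'$ when $\ell$ is large. By (c) and \textbf{(A1)}, there are paths from $0$ to $v$ and from $v'$ to $z$. Each has duration at most $6C_0\ell$. By (a) and $\omega\geq0$, each has $W_0\geq-6C_0^2\ell$ and changes $X$ by at most $6C_0^2\ell$.

Join them by the part of $\gamma$ between $v$ and $v'$. The resulting path lies in $\{|X|\leq C_1\ell\}$ and has
\[
W_\pm\geq-12C_0^2\ell-\tfrac32\ell-|X(z)|\geq-C_1\ell.\qedhere
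\]
\end{proof}

\section{Gluing lemmas: exclusion of large oscillation}

\subsection{Paths with fixed endpoints}

For $z\in\ZZ^2$ and $L>0$, let $E_\pm(z,L)$ be the event that some path from $0$ to $z$ lies in $\{|X|\leq6L\}$ and has $W_\pm\geq L/4$. The next lemma is where we use that $\lambda_\pm$ are extremal.

\begin{lemma}\label{glue}
For either sign, $\sup_{z\in\ZZ^2}\PP[E_\pm(z,L)]\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
By symmetry we consider the sign $+$. Suppose that there are $q\in(0,1)$ and arbitrarily large $L$ with $\PP[E_+(z,L)]\geq q$ for some $z=z(L)$. Necessarily $z\in\cC\setminus\{0\}$.

STEP 1: A cheap direction. Take $e\in\RR^2$ with $X(e)=-1$. The directional derivative of $g$ at $\xi$ along $e$ is $\min\{\lambda_+(e),\lambda_-(e)\}=\lambda_+(e)$. So, as $s\downarrow0$,
\[
\lambda_+(\xi+se)-g(\xi+se)=o(s),\qquad|X(\xi+se)|=s.
\]
By continuity and homogeneity, there is $u\in\cC^\circ\cap\ZZ^2$, independent of $L$, with
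\[
X(u)\neq0,\qquad\lambda_+(u)-g(u)\leq\frac q{140}|X(u)|.
\]
For large $L$, choose a positive integer multiple $U$ of $u$ with $13L\leq|X(U)|\leq14L$. Then $\lambda_+(U)-g(U)\leq qL/10$. Denote
\[
D_j:=\big(g(U)-G(jU,(j+1)U)\big)^+,\qquad j\geq0.
\]
These variables have the same law, and $0\leq D_j\leq g(U)$. By Lemma \ref{shape} and bounded convergence, $\|D_0\|_{L^2}=o(L)$.

STEP 2: One cycle. Let $E_j$ be the translate of $E_+(z,L)$ by $jU$. The strips $jU+\{|X|\leq6L\}$ are disjoint, so the $E_j$ are independent. Let $J$ be the first $j\geq1$ for which $E_j$ occurs. Then $\PP[J>j]\leq(1-q)^j$ and $\EE[J]\leq1/q$.

Follow maximizing paths through $0,U,\dots,JU$, and then the path provided by $E_J$. We reach $Z:=JU+z$ along a path with
\[
W_+\geq V:=\frac L4-\frac{qL}{10}J-\sum_{j=0}^{J-1}D_j.
\]
By the Cauchy-Schwarz inequality, $V$ is integrable and
\[
\EE[V]\geq\frac L4-\frac L{10}-\|D_0\|_{L^2}\sum_{j\geq0}(1-q)^{j/2}.
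\]
Fix $L$ so large that $\EE[V]>0$.

STEP 3: Repetition. The cycle uses only weights at positive times. The event $\{J=j\}$, and the value of $V$ on it, depend only on weights at times $\leq\tau(jU+z)$. So if we start a new cycle at $Z$ and continue in this way, the cycles produce i.i.d.\ copies of $(Z,V)$.

Let $Z_r$ be the endpoint after $r$ cycles. Almost surely, $Z_r/r\to\zeta:=z+\EE[J]U\in\cC^\circ$. Lemma \ref{shape} and the law of large numbers give
\[
g(\zeta)-\lambda_+(\zeta)=\lim_{r\to\infty}\frac{G(0,Z_r)-\lambda_+(Z_r)}r\geq\EE[V]>0.
\]
This contradicts $g\leq\lambda_+$.
\end{proof}

\subsection{Paths with free endpoints}

Fix an integer $\kappa\geq8C_1$.

\begin{lemma}\label{free}
For each $B\geq1$,
\[
\PP\big[\osc(Bn(\ell),\kappa\ell)>\kappa\ell/2\big]\to0\qquad\text{as }\ell\to\infty.
\]
\end{lemma}

\begin{proof}
Write $n=n(\ell)$, $L=\kappa\ell$ and $Q=Q(Bn,L)$. Suppose the lemma is false. Then for one of the signs, say $+$, there are $\theta>0$ and arbitrarily large $\ell$ such that, with probability at least $\theta$, $Q$ contains a path with $W_+>L/2$. We glue a link to each end of such a path.

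STEP 1: A grid. For each $(i,j)\in\ZZ^2$, choose a lattice point within $C_0$ of the point with coordinates $(\tau,X)=(in/8,j\ell)$. For every $v\in Q\cap\ZZ^2$, fix two of the chosen points, $y^+(v)$ and $y^-(v)$, such that $y^+(v)-v$ and $v-y^-(v)$ satisfy \eqref{range}. This is possible when $\ell$ is large. Let $\cN$ be the set of all the $y^\pm(v)$. Its cardinality is bounded in terms of $B$ and $\kappa$ only.

STEP 2: The final link. Among the paths in $Q$ with $W_+>L/2$, consider those with the earliest ending time. Let $v^*$ be the lexicographically first of their endpoints. The event $\{v^*=v\}$ depends only on weights at times $\leq\tau(v)$. So it is independent of the existence of an $\ell$-link from $v$ to $y^+(v)$.

Sum over $v$ and use Lemma \ref{link}. With probability at least $\theta\varepsilon/8$, there is a path that
\begin{equation}\label{half}
\text{starts in $Q$, ends in $\cN$, lies in $\{|X|\leq3L\}$, and has $W_+>L/2-C_1\ell$.}
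\end{equation}

STEP 3: The initial link. Among \emph{all} paths satisfying \eqref{half}, consider those with the latest starting time. Let $v_*$ be the lexicographically first of their starting points. The event $\{v_*=v\}$ depends only on weights at times $>\tau(v)$. So it is independent of the existence of an $\ell$-link from $y^-(v)$ to $v$. On such a link, $|X|\leq2L+2\ell+C_1\ell\leq3L$.

Hence, with probability at least $\theta(\varepsilon/8)^2$, two points of $\cN$ are joined by a path in $\{|X|\leq3L\}$ with
\[
W_+>L/2-2C_1\ell\geq L/4.
\]
Choose the most likely pair of points and translate the first one to the origin. We obtain a point $z$ with
\[
\PP[E_+(z,L)]\geq\theta(\varepsilon/8)^2|\cN|^{-2}.
\]
The right side is bounded away from zero as $\ell\to\infty$. This contradicts Lemma \ref{glue}.
\end{proof}

\section{Differentiability of the shape function}

For bounded weights, \eqref{S2} is automatic when $\ell$ is large. Lemma \ref{free} then gives $n(\kappa\ell)/n(\ell)\to\infty$, which already contradicts \eqref{scale}. In general we must also keep track of \eqref{S2}.

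\begin{proof}[Proof of Theorem \ref{thmG}]
Put $n_j:=n(\kappa^j)$, and call $j$ \emph{slow} if $n_{j+1}\leq\kappa^4n_j$. By \eqref{scale}, $n_j\leq C\kappa^{3j}$, so infinitely many $j$ are slow. Fix $\beta$ with $\max\{1/2,\kappa^{p-p_0}\}<\beta<1$.

\medskip
\textbf{Claim:} If $j$ is slow and large enough, then $\Phi(\kappa^{j+2})\geq\beta\,\Phi(\kappa^{j+1})>0$, and $j+1$ is slow.

\medskip
Let $L=\kappa^{j+1}$ and $N=n_{j+1}+1\leq2\kappa^4n_j$. By Lemma \ref{free} with $B=2\kappa^4$,
\begin{equation}\label{theta}
\PP[\osc(N,L)>L/2]\leq\theta_j,
\end{equation}
where $\theta_j\to0$. So \eqref{S1} holds at $(N,L)$ when $j$ is large. By the definition of $n_{j+1}$, the oscillation at $(N,L)$ is large. Therefore \eqref{S2} fails:
\begin{equation}\label{fail}
\Phi(L)>\varepsilon L^{p-1}/N.
\end{equation}

At least $cNL$ sites are endpoints of one-step paths in $Q(N,L)$. If one of them has weight greater than $L$, then $\osc(N,L)\geq L-C_0>L/2$. By \eqref{theta} and independence,
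\[
1-\theta_j\leq\exp\big(-cNL\,\PP[\omega_0>L]\big).
\]
Thus $NL\,\PP[\omega_0>L]\leq C\theta_j$ for large $j$. With \eqref{fail}, this gives
\[
\Phi(L)-\Phi(\kappa L)\leq(\kappa L)^p\,\PP[\omega_0>L]\leq C\kappa^p\varepsilon^{-1}\theta_j\,\Phi(L).
\]
So $\Phi(\kappa L)\geq\beta\,\Phi(L)>0$ when $j$ is large. Finally, by \eqref{S2} at $(n_{j+2},\kappa L)$ and by \eqref{fail},
\[
n_{j+2}\leq\frac{\varepsilon(\kappa L)^{p-1}}{\Phi(\kappa L)}\leq2\kappa^{p-1}N\leq4\kappa^2n_{j+1}\leq\kappa^4n_{j+1}.
\]
This proves the Claim.

\medskip
By induction, all large $j$ are slow, and $\Phi(\kappa^j)\geq c\beta^j$ for some $c>0$. On the other hand, \textbf{(A2)} gives
\[
\Phi(\kappa^j)\leq\kappa^{(p-p_0)j}\,\EE[\omega_0^{p_0}].
\]
These bounds are incompatible, because $\beta>\kappa^{p-p_0}$. Hence $g$ is differentiable at $\xi$.

If the law of $\omega_0$ is continuous or unbounded, then \textbf{(A3)} holds at every $\xi\in\cC^\circ$. A differentiable concave function on an open convex set is $C^1$, which completes the proof.
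\end{proof}

\begin{thebibliography}{99}

\bibitem{ATY} S. N. Armstrong, H. V. Tran and Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension}, J. Differential Equations 261 (2016), 2702--2737.

\bibitem{AD} A. Auffinger and M. Damron, \emph{Differentiability at the edge of the percolation cone and related results in first-passage percolation}, Probab. Theory Related Fields 156 (2013), 193--227.

\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006), 1339--1369.

\bibitem{BD1} Y. Bakhtin and D. Dow, \emph{Differentiability of the shape function for directed polymers in continuous space}, arXiv preprint (2023).

\bibitem{BD2} Y. Bakhtin and D. Dow, \emph{Differentiability of limit shapes in continuous first passage percolation models}, arXiv preprint (2024).

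\bibitem{BC} E. Bates and S. Chatterjee, \emph{Fluctuation lower bounds in planar random growth models}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020), 2406--2427.

\bibitem{Gao} H. Gao, \emph{Random homogenization of coercive Hamilton-Jacobi equations in 1d}, Calc. Var. Partial Differential Equations 55 (2016); arXiv:1507.07048.

\bibitem{GRS1} N. Georgiou, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{Stationary cocycles and Busemann functions for the corner growth model}, Probab. Theory Related Fields 169 (2017), 177--222.

\bibitem{GRS2} N. Georgiou, F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{Geodesics and the competition interface for the corner growth model}, Probab. Theory Related Fields 169 (2017), 223--255.

\bibitem{Joh} K. Johansson, \emph{Shape fluctuations and random matrices}, Comm. Math. Phys. 209 (2000), 437--476.

\bibitem{Kes} H. Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986, 125--264.

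\bibitem{KY} E. Kosygina and A. Yilmaz, \emph{Homogenization of nonconvex viscous Hamilton-Jacobi equations in stationary ergodic media in one dimension}, Nonlinearity 38 (2025), 075017.

\bibitem{Lig} T. M. Liggett, \emph{Coupling the simple exclusion process}, Ann. Probab. 4 (1976), 339--356.

\bibitem{MP} J. Mairesse and B. Prabhakar, \emph{The existence of fixed points for the $\cdot/GI/1$ queue}, Ann. Probab. 31 (2003), 2216--2236.

\bibitem{Mar1} J. B. Martin, \emph{Linear growth for greedy lattice animals}, Stochastic Process. Appl. 98 (2002), 43--66.

\bibitem{Mar2} J. B. Martin, \emph{Limiting shape for directed percolation models}, Ann. Probab. 32 (2004), 2908--2937.

\bibitem{NP} C. M. Newman and M. S. T. Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. 23 (1995), 977--1005.

\bibitem{Rez} F. Rezakhanlou, \emph{Continuum limit for some growth models II}, Ann. Probab. 29 (2001), 1329--1372.

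\bibitem{Ros} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. 8 (1970), 273--303.

\bibitem{Rost} H. Rost, \emph{Non-equilibrium behaviour of a many particle process: density profile and local equilibria}, Z. Wahrsch. Verw. Gebiete 58 (1981), 41--53.

\bibitem{Sep} T. Sepp\"al\"ainen, \emph{Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process}, Ann. Probab. 27 (1999), 361--415.

\bibitem{WA} J. Wehr and M. Aizenman, \emph{Fluctuations of extensive functions of quenched random couplings}, J. Statist. Phys. 60 (1990), 287--306.

\end{thebibliography}

\end{document}
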